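\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lstar}{\ell_*}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\proof{\noindent{\bf Proof.}\ \ }
\def\endproof{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\title{Log-concave operators and the quadratic empirical process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
Let $\Gamma$ be a $k\times n$ matrix whose rows are independent copies of an
isotropic log-concave vector. We show that $k^{-1/2}\Gamma$ is almost isometric
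on an arbitrary set $T\subset\R^n$, with an error governed by the expected
suprema of linear processes on $T$. This extends the theorem of Mendelson, Pajor
and Tomczak-Jaegermann on subgaussian operators.

We also determine, up to absolute constants, the expectation of
$\sup_{s,t\in T}|\inr{\Gamma s,\Gamma t}-k\inr{s,t}|$ for every such measure,
every $T$ and every $k$. One consequence is the optimal restricted isometry
estimate for log-concave rows. The main tool is a Chevet type inequality. The
Kannan--Lov\'asz--Simonovits theorem supplies the concentration that it requires.

\section{Introduction}

This article concerns the action of the random operator
$\Gamma=\sum_{i=1}^k\inr{X_i,\cdot}e_i$ on a bounded set $T\subset\R^n$. Here
$X,X_1,\dots,X_k$ are independent and distributed according to an isotropic
measure $\mu$, that is, a centered one with identity covariance. Write
$$
\|z\|_T=\sup_{t\in T}|\inr{z,t}|,\qquad d(T)=\sup_{t\in T}|t|,\qquad
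\lstar(T)=\E\|G\|_T,
$$
where $G$ is a standard Gaussian vector. Mendelson, Pajor and Tomczak-Jaegermann
\cite{MPT} proved that if $\mu$ is subgaussian, then $k^{-1/2}\Gamma$ is almost
isometric on $T\subset S^{n-1}$ once $k$ is a large multiple of $\lstar(T)^2$.
Their results on reconstructing $v\in T$ from $\Gamma v$ all follow from this.
In the form later given to it in \cite{LMPV}, the theorem reads
\begin{equation}\label{eq:known}
\E\sup_{t\in T}\bigl||\Gamma t|-\sqrt k\,|t|\bigr|\le C(\alpha)\,\lstar(T),
\end{equation}
where $\alpha$ is the subgaussian constant. See \cite{KM,Dir,Men16} for related
chaining bounds and \cite{JLPY} for the optimal dependence on $\alpha$.

Log-concave measures need not be subgaussian, and for them sharp results have
required special sets or special measures. The case $T=S^{n-1}$ was settled in
\cite{ALPT}. Sparse vectors were treated in \cite{ALLPT2}, with the loss of an
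iterated logarithm. Mendelson and Paouris \cite{MP} allowed an arbitrary $T$ but
assumed that $\mu$ is unconditional. Their parameter is $\E\|\mathcal E\|_T$,
where $\mathcal E$ has independent symmetric exponential coordinates, and
comparison with $\mathcal E$ fails without unconditionality \cite{ALLPT1}. For
general $\mu$ and $T$ there are upper bounds by chaining functionals
\cite{Men16,DHUW}. The bound in \cite{DHUW} uses $\gamma_1(T)$, which is of order
$n$ for the sphere, where the correct order is $\sqrt n$.

We need no assumption on the set or on the log-concave measure. The parameter
which replaces $\lstar(T)$ is
$$
W_k(T)=W_k(T,\mu)=\sup_{y\in S^{k-1}}\E\Bigl\|\sum_{i=1}^k y_iX_i\Bigr\|_T .
$$

\medskip\noindent{\bf Theorem A }
{\it There is an absolute constant $C$ with the following property. If $\mu$ is
isotropic and log-concave, $T\subset\R^n$ is bounded and $u>0$, then with
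probability at least $1-2e^{-u}$,
$$
\sup_{t\in T}\bigl||\Gamma t|-\sqrt k\,|t|\bigr|\le C\bigl(W_k(T)+u\,d(T)\bigr).
$$}

Since $\E\sup_{t\in T}|\Gamma t|\ge W_k(T)$, the condition $k\gtrsim W_k(T)^2$ is
necessary as well as sufficient for $k^{-1/2}\Gamma$ to be almost isometric on
$T\subset S^{n-1}$. We have $W_k(S^{n-1})\le\sqrt n$. For unconditional $\mu$ we
have $W_k(T)\le C\E\|\mathcal E\|_T$ by \cite{Lat}. Thus the results of
\cite{ALPT} and \cite{MP} just quoted are special cases. The full statement,
Theorem~\ref{thm:dev}, also covers every isotropic subgaussian measure and
contains \eqref{eq:known}.

When $k$ is much larger than $W_k(T)^2$, Theorem~A need not give the true size of
the error. Our second result does. Let $\eps_i$ be independent random signs and put
$$
Z_{s,t}=\inr{\Gamma s,\Gamma t}-k\inr{s,t},\qquad
M_k(T)=\sup_{s\in T}\E\Bigl\|\sum_{i=1}^k\eps_i\inr{X_i,s}X_i\Bigr\|_T .
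$$

\medskip\noindent{\bf Theorem B }
{\it There are absolute constants $c,C>0$ such that for every isotropic
log-concave $\mu$, every bounded $T\subset\R^n$ and every $k\ge1$,
$$
c\bigl(M_k(T)+W_k(T)^2\bigr)\le\E\sup_{s,t\in T}|Z_{s,t}|
\le C\bigl(M_k(T)+W_k(T)^2\bigr).
$$}

Both parameters involve only processes that are linear in $t$. If $T$ is convex
and symmetric, then by polarization the theorem also describes the quadratic
process $\sup_{t\in T}|Z_{t,t}|$. For other sets only the upper bound is claimed
for that process. To our knowledge, no two-sided estimate of this generality was
known, even for log-concave product measures. We prove a version for the uniform
measure on $\{-1,1\}^n$ as well. Section~\ref{sec:ex} shows that the simpler
parameters one might try in Theorems A and B do not suffice.

Next, let $U_m$ be the set of unit vectors with at most $m$ non-zero coordinates,
and let $\delta_m=k^{-1}\sup_{t\in U_m}|Z_{t,t}|$ be the restricted isometry
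constant.

\medskip\noindent{\bf Theorem C }
{\it For every isotropic log-concave $\mu$ and $1\le m\le n$,
$$
\E\,\delta_m\le C\left(\sqrt{\frac{m\log(en/m)}{k}}+\frac{m\log^2(en/m)}{k}\right),
$$
where $C$ is an absolute constant. Neither term can be improved.}

\medskip
The sufficient condition for $\delta_m\le\theta$ in \cite{ALLPT2} is
$m\log^2(2n/m)\log\log 3m\le c(\theta)k$. For identically distributed rows,
Theorem~C removes the factor $\log\log3m$ and gives the right dependence on
$\theta$.

These results rest on the following inequality of Chevet type. We write $(z_i^*)$
for the non-increasing rearrangement of $(|z_i|)$.

\medskip\noindent{\bf Theorem D }
{\it Under the assumptions of Theorem~A, for $u\ge1$, with probability at least
$1-e^{-u}$, all $t\in T$ and $1\le r\le k$ satisfy
$$
\Bigl(\sum_{i\le r}\bigl((\Gamma t)_i^*\bigr)^2\Bigr)^{1/2}
\le C\bigl(W_k(T)+u\,d(T)+|t|\sqrt r\log(ek/r)\bigr).
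$$}

For a single $y$, the tail of $\|\sum y_iX_i\|_T$ is controlled by concentration,
or by the comparison of weak and strong moments proved by Zhang \cite{Zh}. The
difficulty is uniformity in $y$. Splitting $y$ into flat pieces and using the
triangle inequality costs $W_k(T)$ once for each piece. We use a martingale over
the pieces instead, and pay this cost only once.

Log-concavity enters through the recent solution of the
Kannan--Lov\'asz--Simonovits (KLS) conjecture, which we quote from Bizeul, Klartag
and Lehec \cite{BKL}. Their proof builds on a criterion of Song and Zhang; see
also \cite{BK}. Our general theorems assume only concentration of convex
functions, and their proofs do not use KLS.

Section~\ref{sec:emp} reduces the quadratic process to a multiplier process and to
the large coordinates of $\Gamma t$. Section~\ref{sec:op} contains the proofs of
Theorems D, A and B. Section~\ref{sec:rec} treats reconstruction and Theorem~C,
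and Section~\ref{sec:ex} contains the examples.

We write $A\lesssim B$ for $A\le CB$. The constants $c,C>0$ may change from line
to line and depend only on the parameters named at the start of each section. A
set is $\eta$-separated if its distinct points are at distance at least $\eta$.
Symmetrization, contraction, and the inequalities of Bernstein, Sudakov and
Sudakov--Fernique are used as in \cite{LT,BLM}. The quantities $d(T)$, $W_k(T)$,
$M_k(T)$ and $\sup_{s,t}|Z_{s,t}|$ do not change when $T$ is replaced by the closed
convex hull of $T\cup-T$.

\section{Empirical processes}\label{sec:emp}

In this section $X$ is any isotropic vector with
$\|\inr{X,t}\|_{\psi_1}\le\alpha|t|$ for all $t$. Then, for $p\ge1$ and
$\lambda\ge0$,
\begin{equation}\label{eq:psi}
|t|\lesssim\|\inr{X,t}\|_{L_p}\lesssim p|t|,\qquad
\E\inr{X,t}^2\ind_{\{|\inr{X,t}|>\lambda|t|\}}\lesssim|t|^2e^{-c\lambda}.
\end{equation}
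Let $T\subset B_2^n$ be compact, convex and symmetric. Let $\Lambda\subset\R^k$ be
the convex hull of all signed permutations of the vector $(\log(ek/i))_{i=1}^k$.
Fix $b\ge1$, and let $H=H(T)$ be the smallest non-negative (random) number for which
\begin{equation}\label{eq:H}
\Gamma t\in H\,B_2^k+b|t|\Lambda\qquad\mbox{for all }t\in T.
\end{equation}
Constants in this section depend on $\alpha$ and $b$. Treating the large
coordinates separately is an idea of Bourgain \cite{Bou}, developed in
\cite{ALPT}. A decomposition similar to \eqref{eq:H} is used in \cite{MP}.

\begin{Theorem}\label{thm:emp}
Let $q\ge\max(\sqrt k,M_k(T))$. If $q<k$, assume also that
$\lstar(N)\le q/\sqrt k$ for every $\sqrt{q/k}$-separated set $N$ with
$0\in N\subset T$. Then with probability at least $1-3\exp(-q^2/k)$,
$$
\sup_{s,t\in T}|Z_{s,t}|\lesssim q+H^2 .
$$
\end{Theorem}

We begin with the empirical counterpart of \eqref{eq:psi}.

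\begin{Lemma}\label{lem:large}
For all $t\in 2T$ and $\lambda\ge0$,
$$
\sum_{i=1}^k\inr{X_i,t}^2\ind_{\{|\inr{X_i,t}|>\lambda|t|\}}
\lesssim H^2+k|t|^2e^{-c\lambda}.
$$
\end{Lemma}

\proof The left side is at most $4\,{\rm dist}(\Gamma t,K)^2$, where $K$ is the
cube $[-\lambda|t|/2,\lambda|t|/2]^k$. The distance to $K$ is convex,
$1$-Lipschitz and invariant under signed permutations. By \eqref{eq:H},
$$
{\rm dist}(\Gamma t,K)\le2H+b|t|
\Bigl(\sum_{i=1}^k\bigl(\log(ek/i)-\lambda/2b\bigr)_+^2\Bigr)^{1/2}.
$$
Finally, $\sum_i(\log(ek/i)-r)_+^2\le\int_0^{ek}(\log(ek/z)-r)_+^2\,dz=2ek\,e^{-r}$
for $r\ge0$.
\endproof

Taking $\lambda=0$ gives $|\Gamma t|^2\lesssim H^2+k$ on $T$, which proves
Theorem~\ref{thm:emp} for $q\ge k$. So let $\sqrt k\le q<k$, and put
$$
x=q/k,\qquad L=C\log(e/x),\qquad T'=2T\cap\sqrt x\,B_2^n,
$$
where $C\ge1$ is so large that $e^{-cL}\le x$. Note that $\sqrt x\,L^2\lesssim1$.
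Set $\chi_t=\inr{\cdot,t}^2\ind_{\{|\inr{\cdot,t}|>L|t|\}}$. By \eqref{eq:psi} and
Lemma~\ref{lem:large}, for all $t\in2T$ and $h\in T'$,
\begin{equation}\label{eq:err}
\sum_{i=1}^k\chi_t(X_i)+k\E\chi_t(X)\lesssim q+H^2,\qquad
|\Gamma h|^2+k|h|^2\lesssim q+H^2 .
\end{equation}

The next lemma deals with a net. In it and in the following one, the constant
implicit in the hypothesis is absolute.

\begin{Lemma}\label{lem:net}
Let $0\in N\subset T$, with $\log|N|\lesssim q$ and $\lstar(N)\le q/\sqrt k$. With
probability at least $1-\exp(-q^2/k)$ we have
$\max_{s\in N}|Z_{s,s}|\lesssim q+H^2$.
\end{Lemma}

\proof Let $f_s=\min(\inr{\cdot,s}^2,L^2)$ and $V_s=\sum_i(f_s(X_i)-\E f_s(X))$.
Since $0\le\inr{\cdot,s}^2-f_s\le\chi_s$, by \eqref{eq:err} it is enough to show
that $\max_N|V_s|\lesssim q$. We have
$$
|f_s-f_{s'}|\le|\inr{\cdot,s-s'}|\,
\min\bigl(2L,|\inr{\cdot,s}|+|\inr{\cdot,s'}|\bigr).
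$$
The Cauchy--Schwarz inequality and \eqref{eq:psi} give, for integers $j\ge2$,
$$
\E|f_s(X)-f_{s'}(X)|^j\le j!\,L^{j-2}(C|s-s'|)^j .
$$
By Bernstein's inequality, for every $p>0$,
$$
\Pp\bigl(|V_s-V_{s'}|>C|s-s'|(\sqrt{kp}+Lp)\bigr)\le2e^{-p}.
$$
For a process with such increments and $V_0=0$, generic chaining
\cite[Theorem 3.5]{Dir} shows that for $p\ge1$, with probability at least
$1-e^{-p}$,
$$
\max_{s\in N}|V_s|\lesssim\sqrt k\,(\gamma_2(N)+\sqrt p)+L(\gamma_1(N)+p).
$$
Here $\gamma_1,\gamma_2$ are Talagrand's functionals for the Euclidean metric. By
the majorizing measure theorem \cite{Tal},
$\gamma_2(N)\lesssim\lstar(N)\le q/\sqrt k$. An admissible sequence may be taken
equal to $N$ as soon as its cardinality allows, so
$\gamma_1(N)\lesssim\sqrt{\log(e|N|)}\,\gamma_2(N)\lesssim\sqrt x\,q$. The choice
$p=q^2/k=xq$ completes the proof.
\endproof

The cross terms are handled by concentration around $M_k(T)$.

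\begin{Lemma}\label{lem:cross}
Assume $M_k(T)\le q$. Let $0<\rho\le1$, and let $S\subset2T\cap\rho B_2^n$ satisfy
$\rho^2\log|S|\lesssim\sqrt x\,q$. With probability at least $1-\exp(-q^2/k)$,
$$
\sup_{s\in S,\,h\in T'}|Z_{s,h}|\lesssim q+H^2 .
$$
\end{Lemma}

\proof Let $g_{s,h}$ be the product $\inr{\cdot,s}\inr{\cdot,h}$ truncated to the
interval $[-\rho^2L^2,\rho^2L^2]$. Since $|s|\le\rho$,
$$
|\inr{\cdot,s}\inr{\cdot,h}-g_{s,h}|
\le\bigl(\inr{\cdot,s}^2+\inr{\cdot,h}^2-\rho^2L^2\bigr)_+
\le\chi_s+\inr{\cdot,h}^2 .
$$
By \eqref{eq:err}, it is enough to bound
$V_s=\sup_{h\in T'}|\sum_i(g_{s,h}(X_i)-\E g_{s,h}(X))|$. Symmetrization and
contraction give $\E V_s\le16M_k(T)$, and \eqref{eq:psi} gives
$\E g_{s,h}^2(X)\lesssim\rho^2x$. By Talagrand's concentration inequality for
bounded empirical processes \cite[Chapter 12]{BLM}, with probability at least
$1-e^{-p}$,
$$
V_s\lesssim M_k(T)+\rho\sqrt{xkp}+\rho^2L^2p .
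$$
Take $p=\log|S|+xq$. Then $\rho^2p\lesssim\sqrt x\,q$, so the right side is
$\lesssim q$. A union bound over $S$ finishes the proof.
\endproof

\noindent{\bf Proof of Theorem~\ref{thm:emp}.} We have $Z_{s,t}=Z_{v,v}-Z_{w,w}$
with $v=(s+t)/2$ and $w=(s-t)/2$ in $T$, so it suffices to bound $|Z_{t,t}|$. Let
$N$ be a maximal $\sqrt x$-separated subset of $T$ containing $0$. Let $N_1$ be a
maximal $x^{1/4}$-separated subset of $N$. By Sudakov's inequality,
\begin{equation}\label{eq:sud}
\log|N|\lesssim\frac{\lstar(N)^2}{x}\le q,\qquad
\log|N_1|\lesssim\frac{\lstar(N)^2}{\sqrt x}\le\sqrt x\,q .
\end{equation}
For each $s\in N$ choose $\pi(s)\in N_1$ with $|s-\pi(s)|\le x^{1/4}$. Every
$t\in T$ can be written as $s+h$ with $s\in N$ and $h\in T'$, and then
$$
Z_{t,t}=Z_{s,s}+2Z_{\pi(s),h}+2Z_{s-\pi(s),h}+Z_{h,h}.
$$
Lemma~\ref{lem:net} bounds the first term and \eqref{eq:err} bounds the last. For
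the second, use Lemma~\ref{lem:cross} with $S=N_1$ and $\rho=1$. For the third, use
it with $S=\{s-\pi(s):s\in N\}$ and $\rho=x^{1/4}$.
\endproof

The hypothesis on separated sets can be checked by means of any non-degenerate
Bernoulli average on $T$. It is known that a small-ball condition and Sudakov's
inequality for Bernoulli processes bound the cardinality of such sets; see, for
instance, \cite{Men17}. To bound their Gaussian width we use the theorem of Bednorz
and Lata{\l}a \cite{BL}: if $V\subset\R^k$ and
$\E\sup_{v\in V}\sum\eps_iv_i\le B$, then $V\subset V_1+V_2$, where
$\sup_{v\in V_1}\|v\|_{\ell_1}\le CB$ and $\E\sup_{v\in V_2}\inr{G,v}\le CB$.

\begin{Lemma}\label{lem:BL}
Let $U,U_1,\dots,U_k$ be i.i.d.\ vectors with $\E|\inr{U,h}|\ge\kappa|h|$ for all
$h\in\R^n$, and let $R=\E\|\sum_i\eps_iU_i\|_T$. If $q\ge CR/\kappa$, where $C$ is
a suitable absolute constant, then $\lstar(N)\le q/\sqrt k$ for every
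$(q/k)$-separated $N$ with $0\in N\subset T$.
\end{Lemma}

\proof Let $Ah=(\inr{U_i,h})_{i=1}^k$. By symmetrization and contraction, the
non-negative variable $\sup_{h\in2T}(\kappa k|h|-\|Ah\|_{\ell_1})$ has expectation
at most $4R$. By Markov's inequality we may fix a realization of $A$ for which this
variable is at most $12R$ and $\E_\eps\|\sum_i\eps_iU_i\|_T\le3R$.

Decompose $V=A(T)$ as above. For $t\in N$ choose $v(t)\in V_2$ with
$\|At-v(t)\|_{\ell_1}\le C'R$. For distinct $s,t\in N$ we have
$\kappa k|s-t|\ge CR$. Hence, if $C$ is large enough,
$$
\sqrt k\,|v(s)-v(t)|\ge\|v(s)-v(t)\|_{\ell_1}
\ge\kappa k|s-t|-(12+2C')R\ge\tfrac12\kappa k|s-t| .
$$
The Sudakov--Fernique inequality yields
$\E\max_{t\in N}\inr{G,t}\lesssim R/(\kappa\sqrt k)$. Since $0\in N$, the width
$\lstar(N)$ is at most twice this expectation.
\endproof

For $q<k$ a $\sqrt{q/k}$-separated set is $(q/k)$-separated, so the lemma gives
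what Theorem~\ref{thm:emp} requires.

\section{Log-concave operators}\label{sec:op}

The following notions let us treat log-concave and subgaussian measures together.

\begin{Definition}\label{def:conc}
Let $\alpha\ge1$ and $\beta\in\{1,2\}$. The law $\nu$ of a centered vector $Y$ is
{\em $(\alpha,\beta)$-concentrated} if
$\|\varphi(Y)-\E\varphi(Y)\|_{\psi_\beta}\le\alpha$ for every convex $1$-Lipschitz
$\varphi:\R^n\to\R$. The law $\mu$ of $X$ is {\em dominated} by $\nu$ if
$\E\varphi(X)\le\E\varphi(Y)$ for every convex $\varphi$.
\end{Definition}

There are three main examples.
\begin{enumerate}
\item[(a)] The KLS theorem \cite[Theorem 1.1]{BKL} states that every isotropic
log-concave $\mu$ satisfies ${\rm Var}_\mu f\le C\int|\nabla f|^2d\mu$ for locally
Lipschitz $f$, with an absolute constant $C$. By \cite{GM}, such a $\mu$ is
$(\alpha,1)$-concentrated with $\alpha$ absolute, and we take $\nu=\mu$.
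\item[(b)] A centered product measure on $[-a,a]^n$, $a\ge1$, is
$(Ca,2)$-concentrated, by Talagrand's convex distance inequality
\cite[Chapter 7]{BLM}. Again we take $\nu=\mu$.
\item[(c)] If $X$ is centered and $\|\inr{X,t}\|_{\psi_2}\le a|t|$ for all $t$,
then $\mu$ is dominated by the law $\nu$ of $CaG$ \cite[Theorem 1.1]{vH}. This law
is $(C'a,2)$-concentrated, and $W_k(T,\nu)=Ca\,\lstar(T)$.
\end{enumerate}

Throughout this section $\mu$ is isotropic and dominated by an
$(\alpha,\beta)$-concentrated measure $\nu$. We write $W=W_k(T,\nu)$ and $d=d(T)$.
Constants depend only on $\alpha$, and we do not optimize this dependence.
Domination gives $\|\inr{X,t}\|_{\psi_1}\lesssim|t|$, so Section~\ref{sec:emp}
applies. Also $W\ge\E\|X\|_T\gtrsim d$.

Let $Y_i,Y_i'$ be independent copies of $Y$, independent of the $X_i$, and put
$\bar Y_i=Y_i-Y_i'$. These vectors are symmetric, and
$\E\|\sum_iy_i\bar Y_i\|_T\le2W|y|$ for $y\in\R^k$.

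\begin{Lemma}\label{lem:mart}
Let $F:(\R^n)^m\to\R$ be convex, and $a_i$-Lipschitz in its $i$-th variable. For
any signs $\sigma_i$ and any $p>0$, with probability at least $1-e^{-p}$,
$$
F(\sigma_1X_1,\dots,\sigma_mX_m)-\E F(\bar Y_1,\dots,\bar Y_m)
\le C\bigl(\sqrt p\,|a|+p\|a\|_\infty\bigr).
$$
If $\beta=2$, the last term may be omitted.
\end{Lemma}

\proof Let $\varphi$ be convex and $a_i$-Lipschitz, and let $\sigma=\pm1$. Jensen's
inequality gives $\E\varphi(\sigma Y)\le\E\varphi(\bar Y_1)$. For $\lambda\ge0$ the
function $e^{\lambda\varphi}$ is convex, so
$$
\E e^{\lambda(\varphi(\sigma X)-\E\varphi(\bar Y_1))}
\le\E e^{\lambda(\varphi(\sigma Y)-\E\varphi(\sigma Y))}\le e^{C\lambda^2a_i^2}.
$$
The last step holds for $\lambda a_i\le c$, and for all $\lambda\ge0$ if $\beta=2$.
Apply this for $i=m,\dots,1$ in turn, conditionally on $X_1,\dots,X_{i-1}$, to
$\varphi(z)=\E_{\bar Y}F(\sigma_1X_1,\dots,\sigma_{i-1}X_{i-1},z,\bar Y_{i+1},\dots,\bar Y_m)$.
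This bounds the Laplace transform of the difference in the lemma by
$e^{C\lambda^2|a|^2}$ for $\lambda\|a\|_\infty\le c$, and for all $\lambda\ge0$ if
$\beta=2$. Now use Chernoff's bound.
\endproof

The next theorem contains Theorem~D, because the $r$ largest coordinates of a
vector in $\Lambda$ have Euclidean norm at most $C\sqrt r\log(ek/r)$.

\begin{Theorem}\label{thm:chevet}
Let $T\subset\R^n$ be bounded and $u\ge1$. With probability at least $1-e^{-u}$,
$$
\Gamma t\in C(W+u^{1/\beta}d)\,B_2^k+C|t|\Lambda\qquad\mbox{for all }t\in T.
$$
\end{Theorem}

\proof First let $d\le1$, so that $\|\cdot\|_T$ is $1$-Lipschitz. We claim that
with probability at least $1-e^{-u}$, every $y\in S^{k-1}$ satisfies
\begin{equation}\label{eq:dual}
\Bigl\|\sum_{i=1}^ky_iX_i\Bigr\|_T
\lesssim W+u^{1/\beta}+\sum_{i=1}^ky_i^*\log(ek/i).
\end{equation}

Let $J=\lfloor\log_2k\rfloor$. For $0\le j\le J$ put
$$
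B_j=\{i\le k:2^j\le i<2^{j+1}\},\qquad p_j=2^j\log(ek/2^j).
$$
The numbers $p_j$ increase with $j$, and $2^j\le p_j\le k$. Call $(a_j)_{j=0}^J$ a
{\em profile} if it is non-increasing, takes values in $\{2^{-l}:0\le l\le J+1\}$,
and satisfies $\sum_j2^ja_j^2\le9$. There are at most $4^{J+1}\le e^{2p_0}$
profiles. A {\em pattern of depth $j$} consists of disjoint sets
$I_0,\dots,I_j\subset\{1,\dots,k\}$ with $|I_l|=|B_l|$, together with signs
$\sigma_i$ on their union. The logarithm of the number of such patterns is at most
$\sum_{l\le j}2^l\log(2ek/2^l)\le5p_j$.

Given a profile and a pattern of depth $J$, define for $-1\le j\le J$
$$
\Phi_j=\E_{\bar Y}\Bigl\|\sum_{l\le j}a_l\sum_{i\in I_l}\sigma_iX_i
+\sum_{l>j}a_l\sum_{i\in B_l}\bar Y_i\Bigr\|_T .
$$
Then $\Phi_{-1}\le6W$. The essential point is that $\Phi_j$ depends only on the
profile and on the pattern up to depth $j$. So for $j\ge0$ there are at most
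$e^{7p_j}$ different pairs $(\Phi_{j-1},\Phi_j)$.

Let $j_0$ be the largest $j$ with $p_j\le u$, and let $j_0=-1$ if there is none.
For $j>j_0$, condition on the $X_i$ with $i\in I_0\cup\dots\cup I_{j-1}$ and apply
Lemma~\ref{lem:mart} to the vectors indexed by $I_j$, with $p=9p_j$. This gives
$$
\Phi_j-\Phi_{j-1}\lesssim a_j\bigl(\sqrt{2^jp_j}+p_j\bigr)\lesssim a_jp_j
$$
for all profiles and patterns, outside an event of probability
$e^{-2p_j}\le e^{-u}e^{-2^j}$. If $j_0\ge0$, apply the lemma once to all the vectors
indexed by $I_0\cup\dots\cup I_{j_0}$, with $p=9u$. This gives
$\Phi_{j_0}-\Phi_{-1}\lesssim u^{1/\beta}$ for all profiles and patterns, outside
an event of probability $e^{-2u}$. These probabilities sum to less than $e^{-u}$.
On the remaining event,
\begin{equation}\label{eq:PhiJ}
\Phi_J\lesssim W+u^{1/\beta}+\sum_{j=0}^Ja_jp_j
\end{equation}
for every profile and every pattern.

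Given $y\in S^{k-1}$, let $I_j$ be the set of positions of the $y_i^*$ with
$i\in B_j$. Let $a_j$ be the least element of $\{2^{-l}:0\le l\le J+1\}$ that is at
least $y^*_{2^j}$. Then $a_j\le\max(2y^*_{2^j},2^{-J-1})$. Since
$\sum_j2^j(y^*_{2^j})^2\le2$, the sequence $(a_j)$ is a profile. Moreover,
$$
\sum_ja_jp_j\le2\sum_jy^*_{2^j}p_j+\frac1k\sum_jp_j
\lesssim\sum_iy_i^*\log(ek/i)+1 .
$$
As $|y_i|\le a_j$ on $I_j$, convexity bounds $\|\sum_iy_iX_i\|_T$ by the maximum of
$\Phi_J$ over the signs. Thus \eqref{eq:PhiJ} implies \eqref{eq:dual}.

The left side of \eqref{eq:dual} is $\sup_{t\in T}|\inr{\Gamma t,y}|$, and the right
side is the support function of $(W+u^{1/\beta})B_2^k+\Lambda$. By separation and
scaling, for any bounded $T$ and any $\rho\ge d(T)$, with probability at least
$1-e^{-u}$,
$$
\Gamma(T)\subset C(W+u^{1/\beta}\rho)B_2^k+C\rho\Lambda .
$$
Apply this to $T\cap\rho B_2^n$ for $\rho=2^{-r}d$, $r=0,1,\dots$, with $u+r+1$ in
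place of $u$. The exceptional probabilities sum to less than $e^{-u}$, and
$2^{-r}(u+r+1)^{1/\beta}\lesssim u^{1/\beta}$. For $t\ne0$, use the value of $r$ for
which $\rho/2<|t|\le\rho$.
\endproof

From now on $b$ in \eqref{eq:H} is the constant of Theorem~\ref{thm:chevet}. Thus,
for convex symmetric $T$ with $d=1$,
\begin{equation}\label{eq:Htail}
\Pp\bigl(H>C(W+u^{1/\beta})\bigr)\le e^{-u}\quad(u\ge1),\qquad\E H^2\lesssim W^2 .
\end{equation}
We turn to the multiplier process, in which the multipliers $\inr{X_i,s}$ are not
independent of the $X_i$.

\begin{Lemma}\label{lem:mult}
For every bounded $T$ we have $M_k(T)\lesssim\sqrt k\,d\,W$.
\end{Lemma}

\proof We may assume that $T$ is compact, convex and symmetric, and that $d=1$. For
$I\subset\{1,\dots,k\}$ and $z\in(\R^n)^k$ put
$\Psi_I(z)=\E_\eps\|\sum_{i\in I}\eps_iz_i\|_T$. By Jensen's inequality $\Psi_I$
increases with $I$. Let $\mathcal V$ be the set of sequences
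$v_i=\E_\eps[\eps_i\,t(\eps)]$, $i\le k$, where $t$ ranges over all maps from
$\{-1,1\}^k$ to $T$. Then
$$
\Psi_I(z)=\max_{v\in\mathcal V}\sum_{i\in I}\inr{z_i,v_i},
$$
and $\sum_i|v_i|^2\le1$ on $\mathcal V$ by Bessel's inequality.

For $m=2^j\le k$ let $D_m=\max_{|I|\le m}\Psi_I(X_1,\dots,X_k)$, and put
$D_{1/2}=0$. For $|I|\le m$ define
$$
F_I(z)=\sup_{v\in\mathcal V}\sum_{i\in I}\inr{z_i,v_i}\ind_{\{|v_i|^2\le2/m\}} .
$$
Fewer than $m/2$ indices have $|v_i|^2>2/m$. Therefore
$$
D_m\le\max_{|I|\le m}F_I(X_1,\dots,X_k)+D_{m/2}.
$$
The function $F_I$ is convex, and it is $\sqrt{2/m}$-Lipschitz in each $z_i$,
$i\in I$. Also $0\le F_I\le\Psi_I$, so
$\E F_I(\bar Y_1,\dots,\bar Y_k)\le2W\sqrt m$. There are at most $(ek/m)^m$ sets
$I$. Lemma~\ref{lem:mart} with $p=m\log(ek/m)+w$ shows that for $w>0$, with
probability at least $1-e^{-w}$,
$$
\max_{|I|\le m}F_I(X_1,\dots,X_k)\lesssim\sqrt m\,\bigl(W+\log(ek/m)+w\bigr).
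$$
Integrating and summing the recursion, we obtain
$\|D_m\|_{L_2}\lesssim\sqrt m\,(W+\log(ek/m))$.

Fix $s\in T$ and let $\xi_i=\inr{X_i,s}$. We have
$m(\xi_m^*)^2\le m\lambda^2+\sum_i\xi_i^2\ind_{\{|\xi_i|>\lambda\}}$. With
$\lambda=C\log(ek/m)$, \eqref{eq:psi} gives $\|\xi^*_m\|_{L_2}\lesssim\log(ek/m)$.
Split the indices into dyadic blocks according to the size of $|\xi_i|$, and use
the contraction principle on each block. This gives
\begin{align*}
\E\Bigl\|\sum_i\eps_i\xi_iX_i\Bigr\|_T
&\le\sum_{2^j\le k}\E\,\xi^*_{2^j}D_{2^j}\\
&\lesssim\sum_{2^j\le k}2^{j/2}\log(ek/2^j)\bigl(W+\log(ek/2^j)\bigr)
\lesssim\sqrt k\,(W+1).
\end{align*}
Since $W\gtrsim1$, the lemma follows.
\endproof

We can now prove the general form of Theorem~A.

\begin{Theorem}\label{thm:dev}
Let $\mu$ be isotropic and dominated by an $(\alpha,\beta)$-concentrated measure
$\nu$. Let $T\subset\R^n$ be bounded and $u>0$. With probability at least
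$1-2e^{-u}$, every $t\in T$ satisfies
\begin{align}
\bigl||\Gamma t|^2-k|t|^2\bigr|
&\lesssim\sqrt k\,|t|\,(W+\sqrt u\,d)+W^2+u^{2/\beta}d^2,\label{eq:quad}\\
\bigl||\Gamma t|-\sqrt k\,|t|\bigr|&\lesssim W+u^{1/\beta}d .\label{eq:dev}
\end{align}
\end{Theorem}

\proof We may assume that $T$ is compact, convex and symmetric with $d=1$. Since
$W\gtrsim1$, we may also assume that $u\ge1$. For $r\ge0$ and $\rho=2^{-r}$ put
$$
T_r=\rho^{-1}T\cap B_2^n,\qquad q_r=C\sqrt k\,\bigl(W/\rho+\sqrt{u+r+3}\bigr).
$$
Then $W_k(T_r,\nu)\le W/\rho$ and $H(T_r)\le H(T)/\rho$. By domination,
$\E\|\sum_i\eps_iX_i\|_{T_r}\le\sqrt k\,W/\rho$. Lemma~\ref{lem:mult} and
Lemma~\ref{lem:BL}, with $U=X$, show that Theorem~\ref{thm:emp} applies to $T_r$
and $q_r$ when $C$ is large. The exceptional probabilities sum to less than
$e^{-u}$. Outside the exceptional events, every $t\in T$ with
$\rho/2<|t|\le\rho$ satisfies
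$$
|Z_{t,t}|\lesssim\rho^2q_r+H(T)^2\lesssim\sqrt k\,|t|\,(W+\sqrt u)+H(T)^2 .
$$
Together with \eqref{eq:Htail} this proves \eqref{eq:quad}. Finally,
$$
\bigl||\Gamma t|-\sqrt k\,|t|\bigr|
\le\min\Bigl(\frac{|Z_{t,t}|}{\sqrt k\,|t|},\,|Z_{t,t}|^{1/2}\Bigr).
$$
Using the first bound if $\sqrt k\,|t|\ge W+u^{1/\beta}$, and the second otherwise,
we get \eqref{eq:dev}.
\endproof

Example (a) gives Theorem~A, and example (c) gives \eqref{eq:known}. For a
subgaussian $X$ that is not centered, one first multiplies $X$ by an independent
random sign, which does not affect $|\Gamma t|$.

When $\mu$ itself is concentrated, as in examples (a) and (b), we obtain the exact
order. This is the general form of Theorem~B.

\begin{Theorem}\label{thm:exact}
Let $\mu$ be isotropic and $(\alpha,\beta)$-concentrated, and let $T\subset\R^n$ be
bounded. Put $Q=\E\sup_{s,t\in T}|Z_{s,t}|$. Then
$$
M_k(T)+W_k(T,\mu)^2\lesssim Q+\sqrt k\,d^2\lesssim M_k(T)+W_k(T,\mu)^2 .
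$$
If $\mu$ is log-concave, then $Q\gtrsim\sqrt k\,d^2$, so the term $\sqrt k\,d^2$ may
be omitted.
\end{Theorem}

\proof Take $\nu=\mu$ and write $M=M_k(T)$. We may assume that $T$ is compact,
convex and symmetric with $d=1$. Fix a unit vector $s_0\in T$, and let
$\xi=\inr{X,s_0}$ and $\xi_i=\inr{X_i,s_0}$. By Khintchine's inequality,
$M\ge\E|\sum_i\eps_i\xi_i^2|\gtrsim\sqrt k$.

{\em Separated sets.} By the Paley--Zygmund inequality, the event
$A=\{|\xi|\ge1/2\}$ has probability at least $c$. Let $P$ be the orthogonal
projection onto the span of those eigenvectors of $\E(X\otimes X\mid A)$ whose
eigenvalues are at most $1/4$, and let $D$ be its rank. Then $\E|PX|^2=D$ and
$\E(|PX|^2\mid A)\le D/4$. By concentration, $\sigma^2={\rm Var}|PX|\lesssim1$.
Hence
$$
\sqrt D\le\E|PX|+\sigma\le\E(|PX|\mid A)+\frac{\sigma}{\sqrt{\Pp(A)}}+\sigma
\le\frac{\sqrt D}2+C,
$$
and so $D\lesssim1$.

Let $U=\ind_AX+PG$, with $G$ independent of $X$. Then
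$\E\inr{U,h}^2\ge\Pp(A)|h|^2/4$ and $\|\inr{U,h}\|_{L_4}\lesssim|h|$. By H\"older's
inequality, $\E|\inr{U,h}|\gtrsim|h|$. Since $\ind_A\le2|\xi|$, contraction gives
$$
\E\Bigl\|\sum_i\eps_iU_i\Bigr\|_T\le2M+\sqrt{kD}\lesssim M .
$$
By Lemma~\ref{lem:BL}, the hypotheses of Theorem~\ref{thm:emp} hold for every
$q\ge C_1M$, where $C_1$ depends only on $\alpha$.

{\em The upper bound.} For all $q\ge C_1M$ we now have
$$
\Pp\Bigl(\sup_{s,t\in T}|Z_{s,t}|>C(q+H^2)\Bigr)\le3e^{-q^2/k}.
$$
Integrating and using \eqref{eq:Htail}, we get
$Q\lesssim M+\sqrt k+\E H^2\lesssim M+W^2$.

{\em The lower bound.} For $s\in T$, desymmetrization gives
$$
\E\Bigl\|\sum_i\eps_i\inr{X_i,s}X_i\Bigr\|_T
\le2\E\sup_{t\in T}|Z_{s,t}|+\E\Bigl|\sum_i\eps_i\Bigr|\le2Q+\sqrt k .
$$
Thus $q:=C_1(2Q+\sqrt k)\ge C_1M$, and it remains to show that $W^2\lesssim q$. By
Jensen's inequality, for every fixed $I\subset\{1,\dots,k\}$,
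\begin{equation}\label{eq:sub}
\E\sup_{t\in T}\sum_{i\in I}\inr{X_i,t}^2\le Q+|I| .
\end{equation}
If $q\ge k$, this already gives $W^2\le Q+k\lesssim q$.

Suppose that $q<k$, and take $N$ and $T'$ as in the proof of
Theorem~\ref{thm:emp}. Then $T\subset N+T'$, and $\log|N|\lesssim q$ by
\eqref{eq:sud}. Let $y\in S^{k-1}$ and $I=\{i:|y_i|>q^{-1/2}\}$, so that $|I|\le q$.
We have
$$
\Bigl\|\sum_iy_iX_i\Bigr\|_T
\le\sup_{t\in T}\Bigl(\sum_{i\in I}\inr{X_i,t}^2\Bigr)^{1/2}
+\max_{s\in N}\Bigl|\sum_{i\notin I}y_i\inr{X_i,s}\Bigr|
+\sup_{h\in T'}|\Gamma h| .
$$
By \eqref{eq:sub}, the first term has expectation at most $\sqrt{Q+q}$. By
Bernstein's inequality and a union bound, the second has expectation
$\lesssim\sqrt{\log(2|N|)}+q^{-1/2}\log(2|N|)\lesssim\sqrt q$. For the third,
$|\Gamma h|^2\le4\sup_{t\in T}|Z_{t,t}|+q$ on $T'$, so its expectation is at most
$\sqrt{4Q+q}$. Hence $W\lesssim\sqrt q$.

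{\em The log-concave case.} Here $\xi$ is a log-concave variable of variance one,
so its density is bounded by an absolute constant. Therefore
$\E|\xi^2-1|\gtrsim1$. By desymmetrization and Khintchine's inequality,
$Q\ge\E|\sum_i(\xi_i^2-1)|\gtrsim\sqrt k$.
\endproof

The term $\sqrt k\,d^2$ is needed for the uniform measure on $\{-1,1\}^n$, since
there $Q=0$ for $T=\{e_1\}$.

\section{Reconstruction}\label{sec:rec}

We first localize Theorem~\ref{thm:dev}, with the same assumptions on $\mu$ and
$\nu$ and with constants depending only on $\alpha$.

\begin{Corollary}\label{cor:local}
Let $T\subset\R^n$ be star-shaped about $0$ and let $0<\theta<1$. Suppose that
$\rho>0$ satisfies $W_k(T\cap\rho S^{n-1},\nu)\le c\,\theta\rho\sqrt k$. With
probability at least $1-2\exp\bigl(-c\min(\theta^2k,(\theta k)^{\beta/2})\bigr)$,
every $t\in T$ with $|t|\ge\rho$ satisfies
$$
(1-\theta)|t|^2\le\frac{|\Gamma t|^2}{k}\le(1+\theta)|t|^2 .
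$$
\end{Corollary}

\proof Apply \eqref{eq:quad} to $T\cap\rho S^{n-1}$ with
$u=c\min(\theta^2k,(\theta k)^{\beta/2})$. If $t\in T$ and $|t|\ge\rho$, then
$\rho t/|t|\in T$, and the conclusion is homogeneous in $t$.
\endproof

In example (c) this is \cite[Theorem 3.3]{MPT}, apart from the dependence on the
subgaussian constant. To reconstruct a point of a set $K$, take
$T=\{\lambda(y-v):y,v\in K,\ 0\le\lambda\le1\}$. On the event of the corollary, any
$y,v\in K$ either satisfy $|y-v|<\rho$, or else $k^{-1}|\Gamma y-\Gamma v|^2$ equals
$|y-v|^2$ up to a factor $1\pm\theta$. Lower estimates of this kind can also be
obtained by the small-ball method \cite{Men15}. For general log-concave measures
the new part is the two-sided estimate.

For the rest of this section $\mu$ is isotropic and log-concave, and the constants
are absolute. The next result gives Theorem~C by integration.

\begin{Theorem}\label{thm:rip}
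Let $1\le m\le n$ and $u\ge1$. With probability at least $1-2e^{-u}$,
$$
k\,\delta_m\lesssim\sqrt{k\bigl(m\log(en/m)+u\bigr)}+m\log^2(en/m)+u^2 .
$$
\end{Theorem}

\proof Let $T={\rm conv}\,U_m$. For $y\in S^{k-1}$ the vector $V=\sum_iy_iX_i$ is
isotropic and log-concave, so it satisfies \eqref{eq:psi}. Also
$$
\|V\|_T^2=\sum_{j\le m}(V_j^*)^2
\le m\lambda^2+\sum_{j\le n}V_j^2\ind_{\{|V_j|>\lambda\}} .
$$
The choice $\lambda=C\log(en/m)$ gives $W_k(T)\lesssim\sqrt m\log(en/m)$. By
\eqref{eq:Htail}, $H^2\lesssim m\log^2(en/m)+u^2$ with probability at least
$1-e^{-u}$.

Put $p=m\log(en/m)$ and $q=C\sqrt{k(p+u)}$. If $q\ge k$, then
Lemma~\ref{lem:large} gives $k\delta_m\lesssim q+H^2$. Otherwise, let $N$ consist
of $0$ and of a $1/4$-net, with at most $9^m$ points, in the unit sphere of each
$m$-dimensional coordinate subspace. Then $k\delta_m\le2\max_{s\in N}|Z_{s,s}|$.
Moreover $\log|N|\lesssim p\le q$, and $\lstar(N)\lesssim\sqrt p$, so
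$\lstar(N)\le q/\sqrt k$ when $C$ is large. Now apply Lemma~\ref{lem:net}.
\endproof

The first term in Theorem~C is the familiar order of $\E\delta_m$ for the Gaussian
measure when $k\ge m\log(en/m)$, and for smaller $k$ it is dominated by the second.
If $X$ has independent symmetric exponential coordinates, then \eqref{eq:sub} with
$|I|=1$, whose proof applies to the diagonal process on any set, gives
$$
k\,\E\delta_m+1\ge\E\|X\|_{U_m}^2\gtrsim m\log^2(en/m).
$$
So both terms are needed.

\section{Examples}\label{sec:ex}

In this section $k$ is large and the constants are absolute.

\subsection{Simpler parameters do not suffice}

Let $\zeta$ have density proportional to $e^{-|z|}$ on $[-\sqrt k,\sqrt k]$, and let
$n=\lceil e^k\rceil$. Let $X\in\R^n$ have independent coordinates distributed as
$\zeta/\|\zeta\|_{L_2}$. This is an isotropic log-concave product measure. Write
$R_k(T)=\E\|\sum_i\eps_iX_i\|_T$.

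Put $m=\lfloor\sqrt k/2\rfloor$. Since $\Pp(\zeta\ge\sqrt k/2)\ge e^{-\sqrt k}$, any
$m$ given entries of a column of $\Gamma$ have prescribed signs and modulus at least
$c\sqrt k$ with probability at least $e^{-k/2}$. With high probability, therefore,
this happens in some column.

First take $T=B_1^n$. Each of $\E\|X\|_T$, $\lstar(T)$ and $R_k(T)/\sqrt k$ is at
most $C\sqrt k$, the last by Bernstein's inequality. But a vector $y$ with $m$ equal
non-zero coordinates gives $W_k(T)\gtrsim\sqrt{mk}\gtrsim k^{3/4}$. Hence
$$
\E\sup_{t\in T}\bigl||\Gamma t|-\sqrt k\,|t|\bigr|\ge W_k(T)-\sqrt k\gtrsim k^{3/4},
$$
and not even the sum of those three parameters can replace $W_k(T)$ in Theorem~A.

Next take $T=\{e_1\}\cup k^{-1/2}B_1^n$, so that $d(T)=1$. Since
$\|\zeta\|_{\psi_2}\lesssim k^{1/4}$, we have
$$
R_k(T)+\sqrt k\,\lstar(T)+W_k(T)^2\lesssim\sqrt k .
$$
With high probability there is a set $I$ of $m$ indices with
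$|\inr{X_i,e_1}|\ge c\log k$. Condition on the first column and on the signs. For
each $j\ge2$, with probability at least $e^{-k/2}/2$, the terms
$\eps_i\inr{X_i,e_1}\inr{X_i,e_j}$ with $i\in I$ all exceed $c\sqrt k\log k$ and the
remaining terms have a non-negative sum. These events are independent, so
$M_k(T)\gtrsim m\log k\gtrsim\sqrt k\log k$. Thus the multipliers in Theorem~B
cannot be removed: neither $d(T)R_k(T)$ nor $d(T)\sqrt k\,\lstar(T)$ can replace
$M_k(T)$.

\subsection{Concentration cannot be dropped}

Let $X$ be uniform on $\{-1,1\}^n$ with probability $1-1/k$, and standard Gaussian
with probability $1/k$. Its law $\mu$ is isotropic and subgaussian with an absolute
constant. Take $T=B_1^n$, and choose $n$ so that $A=\sqrt{\log n}\ge k$. Then
$$
W_k(T,\mu)\le\sqrt k\,\E\|X\|_\infty\lesssim\frac{A}{\sqrt k},\qquad
M_k(T)\le k\sup_{s\in T}\E|\inr{X,s}|\,\|X\|_\infty\lesssim A\le\frac{A^2}{k}.
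$$
With probability at least $1/2$ some row of $\Gamma$ is Gaussian, so
$\E\sup_{t\in T}|\Gamma t|\gtrsim A$ and $\E\sup_{t\in T}|Z_{t,t}|\gtrsim A^2$. Thus
Theorems A and B, stated with $W_k(T,\mu)$, are false for general subgaussian
measures. For those one must pass to a dominating measure, as in
Theorem~\ref{thm:dev}.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ALLPT1} R.~Adamczak, R.~Lata{\l}a, A.~E.~Litvak, A.~Pajor,
N.~Tomczak-Jaegermann, Chevet type inequality and norms of submatrices,
Studia Math. 210 (2012); arXiv:1107.4066.

\bibitem{ALLPT2} R.~Adamczak, R.~Lata{\l}a, A.~E.~Litvak, A.~Pajor,
N.~Tomczak-Jaegermann, Tail estimates for norms of sums of log-concave random
vectors, Proc. London Math. Soc. 108 (2014); arXiv:1107.4070.

\bibitem{ALPT} R.~Adamczak, A.~E.~Litvak, A.~Pajor, N.~Tomczak-Jaegermann,
Quantitative estimates of the convergence of the empirical covariance matrix in
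log-concave ensembles, J. Amer. Math. Soc. 23 (2010); and Sharp bounds on the rate
of convergence of the empirical covariance matrix, arXiv:1012.0294.

\bibitem{BK} K.~Balasubramanian, S.~Kasiviswanathan, A dimension-free bound on the
Poincar\'e constant of isotropic log-concave measures, arXiv:2610.07728.

\bibitem{BL} W.~Bednorz, R.~Lata{\l}a, On the boundedness of Bernoulli processes,
Ann. of Math. 180 (2014), 1167--1203.

\bibitem{BKL} P.~Bizeul, B.~Klartag, J.~Lehec, Presenting a proof of the
Kannan--Lov\'asz--Simonovits conjecture, arXiv:2610.05474.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, P.~Massart, {\em Concentration Inequalities},
Oxford University Press, 2013.

\bibitem{Bou} J.~Bourgain, Random points in isotropic convex sets, in {\em Convex
Geometric Analysis}, MSRI Publ. 34, 1999.

\bibitem{DHUW} T.~Diao, X.~Hu, V.~V.~Ulyanov, H.~Wang, Uniform concentration for
$\alpha$-subexponential random operators, arXiv:2603.09487.

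\bibitem{Dir} S.~Dirksen, Tail bounds via generic chaining, Electron. J. Probab. 20
(2015).

\bibitem{GM} M.~Gromov, V.~D.~Milman, A topological application of the isoperimetric
inequality, Amer. J. Math. 105 (1983).

\bibitem{vH} R.~van Handel, On the subgaussian comparison theorem, arXiv:2512.18588.

\bibitem{JLPY} H.~Jeong, X.~Li, Y.~Plan, \"O.~Y{\i}lmaz, Sub-Gaussian matrices on
sets: optimal tail dependence and applications, Comm. Pure Appl. Math. 75 (2022).

\bibitem{KM} B.~Klartag, S.~Mendelson, Empirical processes and random projections,
J. Funct. Anal. 225 (2005).

\bibitem{Lat} R.~Lata{\l}a, On weak tail domination of random vectors, Bull. Polish
Acad. Sci. Math. 57 (2009).

\bibitem{LT} M.~Ledoux, M.~Talagrand, {\em Probability in Banach Spaces}, Springer,
1991.

\bibitem{LMPV} C.~Liaw, A.~Mehrabian, Y.~Plan, R.~Vershynin, A simple tool for
bounding the deviation of random matrices on geometric sets, arXiv:1603.00897.

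\bibitem{Men15} S.~Mendelson, Learning without concentration, J. ACM 62 (2015).

\bibitem{Men16} S.~Mendelson, Upper bounds on product and multiplier empirical
processes, Stochastic Process. Appl. 126 (2016), 3652--3680.

\bibitem{Men17} S.~Mendelson, An optimal unrestricted learning procedure,
arXiv:1707.05342.

\bibitem{MPT} S.~Mendelson, A.~Pajor, N.~Tomczak-Jaegermann, Reconstruction and
subgaussian operators, arXiv preprint, June 2005 (whose numbering we use); see also
Geom. Funct. Anal. 17 (2007).

\bibitem{MP} S.~Mendelson, G.~Paouris, On generic chaining and the smallest singular
value of random matrices with heavy tails, J. Funct. Anal. 262 (2012);
arXiv:1108.3886.

\bibitem{Tal} M.~Talagrand, {\em Upper and Lower Bounds for Stochastic Processes},
2nd ed., Springer, 2021.

\bibitem{Zh} H.~Zhang, Weak and strong moments of log-concave measures,
arXiv:2611.18867.

\end{thebibliography}
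}

\end{document}
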